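\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Noncommutative ANRs up to a small corner]
{Which nuclear $C^*$-algebras are noncommutative ANRs up to a small corner?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For matrix targets the answer involves no $K$-theory. Call a
$C^*$-algebra flexibly stable if its approximate representations of
dimension $n$ are close in operator norm to corners of genuine
representations of dimension $n+o(n)$. We prove that a separable
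unital nuclear $C^*$-algebra is flexibly stable if and only if its
largest quasidiagonal quotient is residually finite-dimensional and its
quasidiagonal traces are limits of traces of finite-dimensional
representations. Thus $C(X)$ is flexibly stable for {\em every}
metrizable compactum $X$, and an amenable group is flexibly stable if
and only if it is Hilbert--Schmidt stable. For any number of almost
commuting self-adjoint matrices we give an explicit estimate.
\end{abstract}

\maketitle

\section{Introduction}

A compactum $X$ is a {\em noncommutative AR} if every unital
$*$-homomorphism from $C(X)$ to a quotient $B/J$ lifts to $B$.
Chigogidze and Dranishnikov \cite{CD} proved that these spaces are the
dendrites. S\o rensen and Thiel \cite{ST} then showed that the
noncommutative ANRs, in the sense of Blackadar \cite{Bla}, are the ANRs
of dimension at most one. In both theorems an index excludes higher
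dimensions. We ask how large a part of a homomorphism such obstructions
occupy. We answer this for the quotient map behind almost commuting
matrices, and for all nuclear algebras.

Algebras whose stability we discuss are separable and unital,
representations are unital, and groups are countable. We write ucp for
unital completely positive and RFD for residually finite-dimensional.
On $M_n$ we use the operator norm $\|x\|$, the traces $\Tr$ and
$\tr=\frac1n\Tr$, and the norm $\|x\|_2=\tr(x^*x)^{1/2}$.

An {\em asymptotic representation} of $A$ is a pointwise bounded
sequence of maps $\varphi_k\colon A\to M_{n_k}$ which induces a unital
$*$-homomorphism $\varphi$ in the diagram
\[
\xymatrix{
 & \prod M_{n_k}\ar[d]\\
 A\ar[r]_-{\varphi}\ar@{-->}[ur] & \prod M_{n_k}\big/\bigoplus M_{n_k}.
}
\]
We identify sequences inducing the same $\varphi$. If the dotted
$*$-homomorphism always exists, $A$ is {\em matricially stable}. A
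{\em flexible lift} of $(\varphi_k)$ consists of representations
$\pi_k\colon A\to M_{N_k}$ and isometries $V_k\colon\C^{n_k}\to\C^{N_k}$
such that
\begin{equation}\label{E:flex}
N_k/n_k\to1\quad\text{and}\quad
\|V_k^*\pi_k(a)V_k-\varphi_k(a)\|\to0\quad(a\in A).
\end{equation}
Since $\varphi$ is multiplicative, the projections $V_kV_k^*$ then
asymptotically commute with $\pi_k$. So \eqref{E:flex} says that
$\varphi$ lifts after we add an asymptotic representation of dimension
$o(n_k)$. We call $A$ {\em flexibly stable} if all its asymptotic
representations have flexible lifts. A group $\Gamma$ is flexibly
stable if $C^*(\Gamma)$ is. The notion goes back to Becker and Lubotzky
\cite{BL}.

\begin{ex}\label{E:known}
The following facts are known.
\begin{itemize}
\item[(a)] $C([0,1]^2)$ is matricially stable \cite{Lin}.
\item[(b)] $C([0,1]^3)$ is not matricially stable \cite{Dav}.
\item[(c)] $C(\mathbb T^2)=C^*(\Z^2)$ is not matricially stable \cite{Voi}.
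\item[(d)] For finite-dimensional $X$, the algebra $C(X)$ is matricially
stable if and only if $\dim X\le2$ and $H^2(X;\mathbb Q)=0$ \cite{EnS}.
\item[(e)] $C(\mathbb T^2)$ is flexibly stable \cite{LS}.
\end{itemize}
\end{ex}

The usual proof of (c) also shows that $o(n_k)$ cannot be replaced by
any prescribed rate. Almost commuting unitaries $u,v\in M_n$ have a
winding number $\frac1{2\pi i}\Tr\log(uvu^*v^*)$. It is additive,
invariant under small perturbations, zero for commuting pairs and at
most $n$ in absolute value. It equals $1$ for the clock and shift
matrices, suitably ordered. Let $n_k\to\infty$ and $r_k=o(n_k)$. Take
$r_k+1$ such pairs of size $\lfloor n_k/(r_k+1)\rfloor$ and complete
them by identity blocks to size $n_k$. A summand which makes this
sequence liftable has winding number $-r_k-1$, so its dimension exceeds
$r_k$.

Our main result, Theorem~\ref{T:main}, characterizes the flexibly
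stable nuclear $C^*$-algebras. It does not assume the universal
coefficient theorem. It implies that $C(X)$ is flexibly stable for all
metrizable compacta $X$. It also implies that for amenable groups
flexible stability in the operator norm is equivalent to stability in
the norm $\|\cdot\|_2$. The method covers nonamenable groups such as
$F_2\times\Z^d$ as well. Theorem~\ref{T:matrices} is a quantitative form
of the commutative case, with an independent proof.

The closest earlier result we know is (e), due to Lubotzky and Salomon.
Stability after adding a summand whose size is not required to be small
was studied in \cite{Dad,Wil,FW}. Eilers, Shulman and S\o rensen
\cite{ESS} proved that matricially stable amenable groups are
Hilbert--Schmidt stable. The converse fails by (c), and
Corollary~\ref{C:amenable} shows that it fails only on a small corner.

\section{Dilations of linear size}

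We say that $A$ is {\em linearly RFD} if for every finite $F\subset A$
and $\epsilon>0$ there is a constant $K$ with the following property.
For every $r$ and every ucp map $\psi\colon A\to M_r$ there are a
representation $\sigma$ of dimension at most $Kr$ and an isometry $W$
such that
\[
\|W^*\sigma(a)W-\psi(a)\|\le\epsilon\qquad(a\in F).
\]
It suffices to check this for finite subsets of a set with dense linear
span. The first step of the next proof is a standard approximation; compare
\cite{Dad2}.

\begin{lem}\label{L:tensor}
If $A$ is nuclear and RFD, and $B$ is linearly RFD, then $A\otimes B$ is
linearly RFD.
\end{lem}
\begin{proof}
Fix finite sets of contractions $F\subset A$, $G\subset B$ and
$\epsilon>0$. By nuclearity there are ucp maps $\alpha\colon A\to M_s$
and $\beta\colon M_s\to A$ with $\|\beta\alpha(a)-a\|<\epsilon$ on $F$.
Let $\rho_0$ be a faithful countable direct sum of finite-dimensional
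representations of $A$, each repeated infinitely often. Its range
contains no nonzero compact operators. Hence $\alpha$ is a pointwise
limit of maps $U^*\rho_0(\cdot)U$ with $U$ an isometry
\cite[Proposition 1.7.1]{BO}. We may take the range of $U$ in finitely
many summands. This gives a representation $\theta\colon A\to M_t$ and
a ucp map $\gamma=\beta(U^*\cdot U)\colon M_t\to A$ with
$\|\gamma\theta(a)-a\|\le\epsilon$ on $F$.

Let $\psi\colon A\otimes B\to M_r$ be ucp. By Stinespring's theorem,
\[
\psi\circ(\gamma\otimes\mathrm{id})=Z^*(\mathrm{id}\otimes\rho)(\cdot)Z,
\]
where $\rho$ is a representation of $B$ on a Hilbert space $H$ and
$Z\colon\C^r\to\C^t\otimes H$ is an isometry. The range of $Z$ lies in
$\C^t\otimes H_0$ for a subspace $H_0$ of dimension at most $tr$. Apply
the hypothesis on $B$, for $G$ and $\epsilon$, to the compression of
$\rho$ to $H_0$. We obtain $\sigma$ and $W_0$ with $\dim\sigma\le Ktr$.
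For $W=(1\otimes W_0)Z$, $a\in F$ and $b\in G$ we have
\[
\|W^*(\theta(a)\otimes\sigma(b))W-\psi(a\otimes b)\|\le2\epsilon .
\]
The dimension of $\theta\otimes\sigma$ is at most $Kt^2r$, and neither
$K$ nor $t$ depends on $\psi$ or $r$.
\end{proof}

\begin{cor}\label{C:linear}
Every nuclear RFD algebra is linearly RFD.
\end{cor}
\begin{proof}
Take $B=\C$.
\end{proof}

The following lemma adds a dimension count to an argument of Exel and
Loring \cite{EL}.

\begin{lem}\label{L:free}
If $C^*(\Gamma_1)$ and $C^*(\Gamma_2)$ are linearly RFD, then so is
$C^*(\Gamma_1*\Gamma_2)$.
\end{lem}
\begin{proof}
Fix finite sets $1\in F_i\subset\Gamma_i$, an integer $\ell$ and
$\epsilon>0$. Write a ucp map into $M_r$ as $Z^*\rho(\cdot)Z$. Let $E_j$
be the span of the spaces $\rho(g)Z\C^r$, where $g$ is a product of $j$
elements of $F_1\cup F_2$. Then $\dim E_\ell\le(|F_1|+|F_2|)^\ell r$.

Apply the hypothesis to the compressions of $\rho|_{\Gamma_i}$ to
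$E_\ell$. We get representations $\sigma_i$ of dimension $O(r)$ and
isometries $W_i$ defined on $E_\ell$. After adding trivial summands and
conjugating, the $\sigma_i$ act on one space and $W_1=W_2=W$. Put
$\sigma=\sigma_1*\sigma_2$. If $g\in F_i$ and $\xi\in E_{\ell-1}$ is a
unit vector, then $\rho(g)\xi\in E_\ell$ and
$\operatorname{Re}\langle\sigma(g)W\xi,W\rho(g)\xi\rangle\ge1-\epsilon$.
Thus $\|\sigma(g)W\xi-W\rho(g)\xi\|\le\sqrt{2\epsilon}$. It follows that
$\|\sigma(g)WZ-W\rho(g)Z\|\le\ell\sqrt{2\epsilon}$ for every product $g$
of $\ell$ elements of $F_1\cup F_2$. So $\sigma$ and $WZ$ give the
required approximation.
\end{proof}

The next proposition converts an error in $\|\cdot\|_2$ into a few extra
dimensions. We patch two completely positive maps by a slowly varying
partition of unity, as Arveson does in \cite{Arv}. The additional point
is that one member of the partition has small rank.

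\begin{pro}\label{P:key}
Let $A$ be linearly RFD, let $F\subset A$ be a finite set of
self-adjoint contractions, and let $\epsilon>0$. There is a constant $C$
with the following property. Suppose that $\varphi\colon A\to M_n$ is
ucp, $\pi\colon A\to M_N$ is a representation, $U\colon\C^n\to\C^N$ is
an isometry, and
\[
\|U^*\pi(a)U-\varphi(a)\|_2\le\gamma\qquad(a\in F).
\]
Then there are a representation $\pi'$ of dimension at most
$N+C\gamma^2n$ and an isometry $V$ such that
\[
\|V^*\pi'(a)V-\varphi(a)\|\le4\epsilon\qquad(a\in F).
\]
\end{pro}
\begin{proof}
Put $m=|F|$ and $D_a=U^*\pi(a)U-\varphi(a)$. Let $E_0$ be spanned by the
eigenvectors of the matrices $D_a$, $a\in F$, with eigenvalues outside
$[-\epsilon,\epsilon]$. Then $\dim E_0\le m\gamma^2n/\epsilon^2$, and
each $D_a$ has norm at most $\epsilon$ on $E_0^\perp$. If $E_0=0$, take
$\pi'=\pi$ and $V=U$.

Otherwise fix an integer $\ell\ge4/\epsilon$ and put
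\[
E_{j+1}=E_j+\sum_{a\in F}\varphi(a)E_j,\qquad E=E_{\ell-1}.
\]
Thus $\dim E\le(m+1)^\ell\dim E_0$. Write
$\C^n=H_0\oplus\dots\oplus H_\ell$, where $H_0=E_0$,
$H_j=E_j\ominus E_{j-1}$ for $0<j<\ell$, and $H_\ell=E^\perp$. For
$a\in F$ the matrix $\varphi(a)$ is self-adjoint and maps $E_j$ into
$E_{j+1}$. Hence it is block tridiagonal.

Let $f$ and $g$ act on $H_j$ as the scalars $\sin\frac{\pi j}{2\ell}$
and $\cos\frac{\pi j}{2\ell}$. Then $f^2+g^2=1$, the operator $f$
vanishes on $E_0$, and $g$ vanishes on $E^\perp$. The commutator of
$\varphi(a)$ with $f$ or $g$ consists of two block diagonals, each of
norm at most $2/\ell$. So it has norm at most $\epsilon$, and
\begin{equation}\label{E:patch}
\|f\varphi(a)f+g\varphi(a)g-\varphi(a)\|\le2\epsilon .
\end{equation}

Since $A$ is linearly RFD, there are a representation $\sigma$ of
dimension at most $K\dim E$ and an isometry $W$, defined on $E$, such
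that $W^*\sigma(\cdot)W$ is $\epsilon$-close on $F$ to the compression
of $\varphi$ to $E$. Set
\[
\pi'=\pi\oplus\sigma,\qquad V\xi=Uf\xi\oplus Wg\xi .
\]
Then $V$ is an isometry and
\[
V^*\pi'(a)V=fU^*\pi(a)Uf+gW^*\sigma(a)Wg .
\]
The two terms are within $\epsilon$ of $f\varphi(a)f$ and
$g\varphi(a)g$, respectively. By \eqref{E:patch} the assertion holds
with $C=Km(m+1)^\ell/\epsilon^2$.
\end{proof}

Fix a dense sequence $(a_j)$ in the set of self-adjoint contractions of
$A$. For a ucp map $\varphi\colon A\to M_n$ let
\[
d(\varphi)=\inf\Big\{\frac Nn-1+
\sum_{j\ge1}2^{-j}\|V^*\pi(a_j)V-\varphi(a_j)\|\Big\},
\]
where the infimum is over all $N$, representations
$\pi\colon A\to M_N$ and isometries $V\colon\C^n\to\C^N$. Define
$d_2(\varphi)$ in the same way using $\|\cdot\|_2$. An asymptotic
representation by ucp maps has a flexible lift exactly when
$d(\varphi_k)\to0$.

\begin{cor}\label{C:key}
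Let $A$ be linearly RFD and let $\varphi_k\colon A\to M_{n_k}$ be ucp.
If $d_2(\varphi_k)\to0$, then $d(\varphi_k)\to0$.
\end{cor}
\begin{proof}
Apply Proposition~\ref{P:key} to $F=\{a_1,\dots,a_m\}$. As $C$ does not
depend on $k$, we get $\limsup d(\varphi_k)\le4\epsilon+2^{1-m}$. Let
$m\to\infty$ and $\epsilon\to0$.
\end{proof}

\section{Almost commuting matrices}

In the commutative case we can obtain an explicit bound. We first
construct an infinite-dimensional commuting dilation and then keep only
$N$ of its eigenvectors. They are chosen by the barrier method of
Batson, Spielman and Srivastava \cite{BSS}, with two families of
matrices as in \cite{BDM}. We include a proof of the version we need.

\begin{lem}\label{L:barrier}
Let $\omega\mapsto v_\omega\in\C^n$ and $\omega\mapsto B_\omega\in M_l$
be measurable functions on a measure space, with $B_\omega\ge0$,
$\int v_\omega v_\omega^*=1$ and $\int B_\omega\le1$. Let $N>n$ and
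$\kappa=\sqrt{n/N}$. Then there are points $\omega_1,\dots,\omega_N$ and
numbers $t_j>0$ such that
\[
\sum_jt_jv_{\omega_j}v_{\omega_j}^*\ge N(1-\kappa),\qquad
\sum_jt_jB_{\omega_j}\le\frac{2(l+N)}{1-\kappa}.
\]
\end{lem}
\begin{proof}
Put $\mu=(1-\kappa)/2$. We maintain matrices $X,Y$ and numbers
$\alpha,\beta$ with
\[
X>\alpha,\quad Y<\beta,\quad
\Tr(X-\alpha)^{-1}\le\kappa,\quad\Tr(\beta-Y)^{-1}\le\mu .
\]
Initially $X=0$, $Y=0$, $\alpha=-n/\kappa$ and $\beta=l/\mu$. In each
step we add $tv_\omega v_\omega^*$ to $X$, $tB_\omega$ to $Y$, $1$ to
$\alpha$ and $1/\mu$ to $\beta$. After $N$ steps the lemma follows.

To make a step, put
\begin{align*}
R_0&=(X-\alpha)^{-1},& R&=(X-\alpha-1)^{-1},\\
S_0&=(\beta-Y)^{-1},& S&=(\beta+1/\mu-Y)^{-1}.
\end{align*}
Note that $R>0$, since $\|R_0\|\le\kappa<1$. Consider the functions
\begin{align*}
L(\omega)&=\frac{\langle R^2v_\omega,v_\omega\rangle}{\Tr(R-R_0)}
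-\langle Rv_\omega,v_\omega\rangle,\\
M(\omega)&=\frac{\Tr(S^2B_\omega)}{\Tr(S_0-S)}+\Tr(SB_\omega).
\end{align*}
From $S_0-S\ge S^2/\mu$ and $\Tr S<\mu$ we get $\int M<2\mu$. Next,
$R-R_0=RR_0$, and the Cauchy--Schwarz inequality gives
$(\Tr RR_0)^2\le\Tr R_0\,\Tr R^2R_0\le\Tr R^2R_0$. Hence
\[
\int L=1+\frac{\Tr R^2R_0}{\Tr RR_0}-\Tr RR_0-\Tr R_0\ge1-\kappa=2\mu .
\]
Choose $\omega$ with $L(\omega)>M(\omega)\ge0$ and let $t=1/L(\omega)$.
Write $v=v_\omega$ and $B=B_\omega$. The formula for the inverse of a
rank one perturbation gives
\[
\Tr(X+tvv^*-\alpha-1)^{-1}
=\Tr R-\frac{\langle R^2v,v\rangle}{1/t+\langle Rv,v\rangle}=\Tr R_0 .
\]
The positive matrix $P=tS^{1/2}BS^{1/2}$ has $\Tr P<1$, so
$0<(1-P)^{-1}\le1+P/(1-\Tr P)$. Therefore $Y+tB<\beta+1/\mu$ and
\[
\Tr(\beta+1/\mu-Y-tB)^{-1}
\le\Tr S+\frac{\Tr(S^2B)}{1/t-\Tr(SB)}\le\Tr S_0 .\qedhere
\]
\end{proof}

\begin{lem}\label{L:polar}
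Let $x\in M_n$ and $y\in M_N$ be self-adjoint, and let
$Z\colon\C^n\to\C^N$ satisfy $Z^*Z\ge\alpha>0$. Then the isometry
$V=Z(Z^*Z)^{-1/2}$ satisfies $\|yV-Vx\|\le2\alpha^{-1/2}\|yZ-Zx\|$.
\end{lem}
\begin{proof}
Put $E=yZ-Zx$ and $R=(Z^*Z+\lambda^2)^{-1}$. Since
$[x,Z^*Z]=Z^*E-E^*Z$, we have
\[
yZR-ZRx=(1-ZRZ^*)ER+ZRE^*ZR .
\]
Now $0\le ZRZ^*\le1$ and $\|ZR\|^2\le\|R\|$. So the right side has norm
at most $2\|E\|/(\alpha+\lambda^2)$. It remains to use
$V=\frac2\pi\int_0^\infty ZR\,d\lambda$.
\end{proof}

\begin{thm}\label{T:matrices}
Let $x_1,\dots,x_d\in M_n$ be self-adjoint matrices with
$\|[x_i,x_j]\|\le\delta$, and let $N>n$. Then there are commuting
self-adjoint matrices $y_1,\dots,y_d\in M_N$ and an isometry
$V\colon\C^n\to\C^N$ such that
\[
\|y_iV-Vx_i\|\le12\,d\,\sqrt\delta\;\frac N{N-n}\qquad(i=1,\dots,d).
\]
\end{thm}
\begin{proof}
We may assume that $\delta>0$. We begin with von Neumann's model of
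successive unsharp measurements. Let $g>0$ be the function whose square
is the centered Gaussian density of variance $\sigma^2=d\delta/2$.
Define isometries
\[
G_i\colon\C^n\to L^2(\R,\C^n),\qquad(G_i\xi)(s)=g(s-x_i)\xi .
\]
If $s$ also denotes multiplication by the variable, then
$\|sG_i-G_ix_i\|=\sigma$. The Fourier transform of $G_i\xi$ is
$\hat g(p)e^{-\mathrm ipx_i}\xi$, and
$\|[x_j,e^{-\mathrm ipx_i}]\|\le|p|\delta$. Thus
\[
\|x_jG_i-G_ix_j\|\le\delta\|g'\|_{L^2}=\delta/(2\sigma).
\]
The composition of these isometries is the isometry
\[
T\colon\C^n\to L^2(\R^d,\C^n),\qquad
(T\xi)(s)=K(s)\xi,
\]
where $K(s)=g(s_d-x_d)\cdots g(s_1-x_1)$. Moving $x_i$ through the first
$i-1$ factors, we find
\begin{equation}\label{E:gauss}
\|s_iT-Tx_i\|\le\sigma+(d-1)\frac\delta{2\sigma}\le\sqrt{2d\delta}.
\end{equation}

Let $e_1,\dots,e_n$ be the standard basis. For
$\omega=(s,q)\in\R^d\times\{1,\dots,n\}$ put
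\[
v_\omega=K(s)^*e_q,\qquad
B_\omega=\frac1{2d\delta}\bigoplus_{i=1}^d
(s_i-x_i)v_\omega v_\omega^*(s_i-x_i)\in M_{dn}.
\]
Then $\int v_\omega v_\omega^*=T^*T=1$, and $\int B_\omega\le1$ by
\eqref{E:gauss}. Lemma~\ref{L:barrier} provides points
$\omega_j=(s^{(j)},q_j)$ and weights $t_j$. Define
\[
y_i=\operatorname{diag}(s_i^{(1)},\dots,s_i^{(N)}),\qquad
Z\xi=\big(t_j^{1/2}\langle\xi,v_{\omega_j}\rangle\big)_{j=1}^N .
\]
The two inequalities of that lemma give
\[
Z^*Z\ge N(1-\kappa),\qquad
\|y_iZ-Zx_i\|^2\le2d\delta\,\frac{2(d+1)N}{1-\kappa}.
\]
By Lemma~\ref{L:polar} the polar part $V$ of $Z$ satisfies
\[
\|y_iV-Vx_i\|\le\frac{4\sqrt{d(d+1)\delta}}{1-\kappa}.
\]
Finally, $1-\kappa\ge(N-n)/(2N)$ and $8\sqrt{d(d+1)}\le12d$.
\end{proof}

\noindent REMARK. For $d=2$, Kachkovskiy and Safarov \cite{KS} obtained
a bound $C\sqrt\delta$ with $N=n$. For $d\ge3$ this is impossible by
Example~\ref{E:known}(b). The power of $\delta$ is forced by
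homogeneity. We do not claim that the dependence on $d$ or on $N-n$ is
optimal.

\section{Tracial preliminaries}

By a trace we mean a tracial state. Call it {\em approximable} if it is
a pointwise limit of traces $\tr\circ\,\theta$, where the $\theta$ are
finite-dimensional representations. It is {\em quasidiagonal} if it is
the pointwise limit of $\tr\circ\,\varphi_k$ for an asymptotic
representation by ucp maps. By the Choi--Effros lifting theorem
\cite[Theorem C.3]{BO}, every asymptotic representation of a nuclear
algebra can be given by ucp maps.

The next proposition is a variant of an argument of Hadwin and Shulman
\cite{HS}.

\begin{pro}\label{P:trace}
Let $A$ be nuclear and let $(\varphi_k)$ be an asymptotic representation
of $A$ by ucp maps. If all limit points of $\tr\circ\,\varphi_k$ are
approximable, then $d_2(\varphi_k)\to0$.
\end{pro}
\begin{proof}
It is enough to show that $\liminf d_2(\varphi_k)=0$ along every
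subsequence. So we may assume that $\tr\circ\,\varphi_k\to\tau$, and
that $n_k$ is either constant or tends to infinity. In the first case
the maps $\varphi_k$ have a limit point by compactness. This limit point
is a representation, and we are done.

Let $n_k\to\infty$. Choose representations $\theta_j$ with
$\tr\circ\,\theta_j\to\tau$. Let $j(k)$ tend to infinity so slowly that
$\dim\theta_{j(k)}=o(n_k)$. Let $\pi_k$ be the least multiple of
$\theta_{j(k)}$ whose dimension $N_k$ is at least $n_k$. Then
$N_k/n_k\to1$.

Let $\mathcal M$ be a tracial ultraproduct of the algebras $M_{N_k}$
along a free ultrafilter. The sequences $(\pi_k)$ and
$(\varphi_k\oplus0)$ define two unital $*$-homomorphisms
$A\to\mathcal M$, both with trace $\tau$. They extend to trace-preserving
embeddings of the von Neumann algebra generated by $A$ in the GNS
representation of $\tau$. This algebra is hyperfinite, since $A$ is
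nuclear \cite{Con}. On each finite-dimensional subalgebra the two
embeddings are unitarily conjugate, because $\mathcal M$ is a finite
factor. Hence for every $m$ and $\epsilon>0$ there are unitaries
$u_k\in M_{N_k}$ such that
\[
\|u_k^*\pi_k(a_j)u_k-\varphi_k(a_j)\oplus0\|_2<\epsilon\qquad(j\le m)
\]
for infinitely many $k$. Restricting $u_k$ to $\C^{n_k}$, we obtain
$\liminf d_2(\varphi_k)=0$.
\end{proof}

A group is {\em Hilbert--Schmidt stable} if every sequence of maps into
unitary groups $U(n_k)$ which is asymptotically multiplicative in
$\|\cdot\|_2$ is pointwise asymptotic, in $\|\cdot\|_2$, to a sequence
of representations of the same dimensions. We record some known facts.

\begin{pro}\label{P:groups}
Let $\Gamma$ be amenable.
\begin{enumerate}
\item Every trace on $C^*(\Gamma)$ is quasidiagonal.
\item $\Gamma$ is Hilbert--Schmidt stable if and only if every trace on
$C^*(\Gamma)$ is approximable. In this case $C^*(\Gamma)$ is RFD.
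\end{enumerate}
\end{pro}
\begin{proof}
The algebra $C^*(\Gamma)$ is nuclear, satisfies the universal
coefficient theorem \cite{Tu}, and its canonical trace $\tau_0$ is
faithful. Faithful traces on such algebras are quasidiagonal
\cite[Theorem A]{TWW}. Any trace $\tau$ is the limit of the faithful
traces $(1-t)\tau+t\tau_0$, and the set of quasidiagonal traces is
closed. This proves (1).

The equivalence in (2) is \cite[Theorem 4]{HS}. If $\tau_0$ is
approximable and $a$ vanishes in all finite-dimensional
representations, then $\tau_0(a^*a)=0$, so $a=0$.
\end{proof}

\section{The main theorem}

For a nuclear RFD algebra, the limit traces are a complete obstruction
to lifting a given asymptotic representation flexibly.

\begin{pro}\label{P:single}
Let $A$ be nuclear and RFD. An asymptotic representation $(\varphi_k)$
of $A$ has a flexible lift if and only if all limit points of
$\tr\circ\,\varphi_k$ are approximable. The ``only if'' part holds for
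every $A$.
\end{pro}
\begin{proof}
For $\pi_k$ and $V_k$ as in \eqref{E:flex} we have
\[
|\tr\pi_k(a)-\tr V_k^*\pi_k(a)V_k|\le2\|a\|(1-n_k/N_k).
\]
So $\tr\circ\,\pi_k$ and $\tr\circ\,\varphi_k$ have the same limit
points, and these are approximable.

Conversely, we may assume that the $\varphi_k$ are ucp. Then
$d_2(\varphi_k)\to0$ by Proposition~\ref{P:trace}, and
$d(\varphi_k)\to0$ by Corollaries~\ref{C:linear} and~\ref{C:key}.
\end{proof}

Let $A_{\mathrm{qd}}$ be the quotient of $A$ by the intersection of the
kernels of all homomorphisms induced by asymptotic representations. For
nuclear $A$ this is the largest quasidiagonal quotient of $A$. Every
finite-dimensional representation factors through $A_{\mathrm{qd}}$.

\begin{thm}\label{T:main}
For a separable unital nuclear $C^*$-algebra $A$ the following are
equivalent:
\begin{enumerate}
\item $A$ is flexibly stable;
\item $A_{\mathrm{qd}}$ is RFD, and every quasidiagonal trace on $A$ is
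approximable.
\end{enumerate}
\end{thm}
\begin{proof}
$(1)\Longrightarrow(2)$. Suppose that $a\in A$ vanishes in all
finite-dimensional representations. By \eqref{E:flex},
$\|\varphi_k(a)\|\to0$ for every asymptotic representation. So $a$
vanishes in $A_{\mathrm{qd}}$, and this algebra is RFD. Quasidiagonal
traces are approximable by the ``only if'' part of
Proposition~\ref{P:single}.

$(2)\Longrightarrow(1)$. An asymptotic representation of $A$ comes from
one of $A_{\mathrm{qd}}$. This quotient is nuclear, so we can represent
it by ucp maps $\varphi_k\colon A_{\mathrm{qd}}\to M_{n_k}$. A limit
point of $\tr\circ\,\varphi_k$ pulls back to a quasidiagonal trace on
$A$, which is approximable. The approximating representations factor
through $A_{\mathrm{qd}}$. Hence Proposition~\ref{P:single} applies to
the RFD algebra $A_{\mathrm{qd}}$ and gives a flexible lift. We compose
it with the quotient map.
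\end{proof}

\begin{cor}\label{C:compacta}
If all irreducible representations of $A$ are finite-dimensional, then
$A$ is flexibly stable. In particular, $C(X)$ is flexibly stable for
every metrizable compactum $X$.
\end{cor}
\begin{proof}
Such an algebra is RFD and of type I, hence nuclear, and
$A_{\mathrm{qd}}=A$. Its extreme traces are the normalized traces of
irreducible representations. Their rational convex combinations are
normalized traces of finite-dimensional representations. By the
Krein--Milman theorem every trace is approximable.
\end{proof}

\begin{cor}\label{C:amenable}
An amenable group is flexibly stable in the operator norm if and only if
it is Hilbert--Schmidt stable.
\end{cor}
\begin{proof}
Combine Theorem~\ref{T:main} with Proposition~\ref{P:groups}.
\end{proof}

For example, countable abelian groups, finitely generated nilpotent
groups \cite{ES,LV}, the groups $BS(1,m)$ and the lamplighter group
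\cite{LV} are all flexibly stable.

\begin{cor}\label{C:nonamenable}
Let $\mathcal G$ be the smallest class of groups which contains the
trivial group and is closed under finite free products and under direct
products with Hilbert--Schmidt stable amenable groups. Every group in
$\mathcal G$ is flexibly stable.
\end{cor}
\begin{proof}
Let $\Gamma\in\mathcal G$. By Proposition~\ref{P:groups} and
Lemmas~\ref{L:tensor} and~\ref{L:free}, the algebra $C^*(\Gamma)$ is
linearly RFD.

It also has the local lifting property, which is preserved by free
products \cite{Pis} and by tensor products with nuclear algebras
\cite{Kir}. Hence any asymptotic representation can be given by ucp maps
$\varphi_k$. Indeed, we lift it on an increasing sequence of
finite-dimensional operator systems with dense union, extend the
coordinates by Arveson's theorem, and take a diagonal sequence.

Finally, $\Gamma$ is Hilbert--Schmidt stable. This property clearly
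passes to free products, and it passes to direct products when one
factor is amenable \cite[Corollary D]{IS}. Thus $d_2(\varphi_k)\to0$,
and Corollary~\ref{C:key} completes the proof.
\end{proof}

\noindent REMARK. These results concern matrix targets only. They do not
decide which nuclear algebras are stable with $N_k=n_k$. Nor do they
settle Blackadar's question \cite{Bla} of whether every separable
$C^*$-algebra is an inductive limit of semiprojective ones.

\end{document}
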